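\documentclass[11pt]{article}
\usepackage[margin=1.0in]{geometry}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,mathtools,dsfont}
\usepackage[colorlinks,citecolor=blue,linkcolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\one}{\mathds{1}}
\newcommand{\eps}{\varepsilon}

\title{Sharp ballisticity threshold for random walks\\ in two-valued random environment}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Each site of $\Z^d$, $d\ge3$, independently receives one of two jump distributions with different means, the first with probability $p$. Under a non-degeneracy condition satisfied by all elliptic nearest-neighbour walks, we prove that the velocity is continuous and strictly monotone in $p$. The walk is therefore ballistic for every $p$ with at most one exception. Away from that value its regeneration times have all moments and it satisfies a quenched invariance principle. The disorder may be arbitrarily strong and the bias arbitrarily weak. The proof combines a decision-tree inequality with a representation of the derivative in $p$ by a dual walk.
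\end{abstract}

\section{Introduction}

Much is known about a random walk in i.i.d.\ random environment (RWRE) once it is known to be ballistic. For instance, Scali \cite{Sca} proves a quenched invariance principle in $d\ge2$ from Sznitman's condition $(T)_\gamma$ and a second moment of the regeneration times. It is much harder to say which laws of the environment satisfy such hypotheses. One expects that in $d\ge2$ zero speed is a borderline phenomenon, destroyed by any bias, however strong the disorder. We prove this in $d\ge3$ for environments that take two values.

\subsection{Model and main result}

Let $\mu^+$ and $\mu^-$ be probability measures on $\Z^d$. Under $\mathbf P_p$, with expectation $\mathbf E_p$, let $(\xi_x)_{x\in\Z^d}$ be independent Bernoulli variables of parameter $p$. The quenched law $P^\xi_x$ is that of the Markov chain $X$ started at $x$ whose step from a site $y$ has law $\mu^+$ if $\xi_y=1$ and law $\mu^-$ if $\xi_y=0$. The annealed law is $\PP_p=\mathbf E_p[P_0^\xi(\cdot)]$. Our assumptions are the following.

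\begin{description}
\item[Condition (S)] The measures $\mu^+$ and $\mu^-$ have finite support, and their means $v^+$ and $v^-$ are different.
\item[Condition (N)] There is a linear map $\Pi\colon\R^d\to\R^2$ with $\Pi v^+=\Pi v^-$ such that neither $\Pi(\operatorname{supp}\mu^+)$ nor $\Pi(\operatorname{supp}\mu^-)$ is contained in a line.
\end{description}

Together these force $d\ge3$. We call the walk \emph{elliptic nearest-neighbour} if both supports equal $\{\pm e_1,\dots,\pm e_d\}$. For such a walk in $d\ge3$, Condition (N) is automatic. If $v^+=v^-$, then $X_n-nv^+$ is a martingale and the velocity does not depend on $p$.

Given $\ell\ne0$, the first regeneration time $\tau_1$ in direction $\ell$ is the first $n\ge1$ such that $X_j\cdot\ell<X_n\cdot\ell\le X_k\cdot\ell$ for all $j<n\le k$.

\begin{theorem}\label{thm:main}
Assume (S) and (N). There is a continuous, strictly increasing function $\rho$ from $[0,1]$ onto itself such that, with
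\[
v(p)\coloneqq\rho(p)\,v^++(1-\rho(p))\,v^-,
\]
the following statements hold for every $p\in[0,1]$.
\begin{enumerate}
\item[(i)] For all $\eps,A>0$ we have $\PP_p(|X_n-nv(p)|>\eps n)=O(n^{-A})$. In particular $X_n/n\to v(p)$ almost surely.
\item[(ii)] If $v(p)\ne0$, then $\tau_1$ has all moments in every direction $\ell\in\Z^d$ with $\ell\cdot v(p)>0$. Moreover, for $\mathbf P_p$-almost every $\xi$, the process $(X_{\lfloor nt\rfloor}-\lfloor nt\rfloor v(p))/\sqrt n$ converges in law under $P_0^\xi$ to a Brownian motion with deterministic covariance matrix.
\item[(iii)] If $v(p)\ne0$ and the walk is elliptic nearest-neighbour, then condition $(T)$ holds.
\end{enumerate}
Consequently, $v$ vanishes at exactly one point $p_c$ if the segment $[v^-,v^+]$ contains the origin, and nowhere otherwise.
\end{theorem}

Thus an elliptic nearest-neighbour two-valued walk with $v^+\ne v^-$ in $d\ge3$ satisfies the hypotheses of \cite{Sca} if and only if $p\ne p_c$. Symmetry often identifies the threshold. If $\mu^-$ is the image of $\mu^+$ under $x\mapsto-x$, then $X$ and $-X$ have the same law under $\PP_{1/2}$, which gives the following.

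\begin{corollary}\label{cor:sym}
Assume (S), (N) and $\mu^-(x)=\mu^+(-x)$ for all $x$. Then the walk is ballistic if and only if $p\ne1/2$.
\end{corollary}

This covers the \emph{orthant model} in every $d\ge3$. There $\mu^\pm$ is uniform on $\{\pm e_1,\dots,\pm e_d\}$ with the corresponding sign throughout, and one can take $\Pi x=(x_1-x_3,x_2-x_3)$.

\begin{remark}
The theorem is false in $d=1$. If $\mu^+(1)=\mu^-(-1)=\beta\in(1/2,1)$ for a nearest-neighbour walk, the speed is zero for all $p\in[1-\beta,\beta]$ by \cite{Sol}. We expect the theorem to hold in $d=2$, but we do not prove it. In the plane the bound of Lemma~\ref{lem:green} becomes a power of $N$, which Proposition~\ref{prop:response} does not beat.
\end{remark}

\subsection{Motivation and main contribution}

For uniformly elliptic nearest-neighbour walks in $d\ge2$, directional transience has recently been shown to imply ballisticity \cite{OAI}. That result, which we do not use, leaves open which laws are directionally transient. Kalikow's criterion \cite{Kal,SZ} applies when the drift dominates the disorder. The finite-volume criteria of \cite{Szn02,BDR} are general but hard to check outside perturbative regimes such as that of \cite{Szn03}. For Dirichlet environments an exact time-reversal property gives non-perturbative answers, see \cite{ST}.

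Two-valued environments have been studied in depth by Holmes and Salisbury. They showed that the velocity, where it exists, is weakly monotone in $p$ \cite{HS12,HS14}, and we use their coupling. They gave percolation criteria for ballisticity of non-elliptic models such as the orthant model \cite{HS17}, and they recently proved that the velocity is deterministic \cite{HS26}. So the law of large numbers in (i) is not new, although our proof is independent and quantitative. Weak monotonicity does not prevent the velocity from vanishing on an interval, as it does in $d=1$. Strict monotonicity was obtained by Holmes and Sun \cite{HSun} through a lace expansion, for high-dimensional walks with a non-random component as in \cite{BSZ}. We know of no earlier proof of Corollary~\ref{cor:sym} in $d=3$, even for a walk whose only random feature is the sign of a drift along $e_1$.

Our proof studies the time spent on sites of the first type and its mean,
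\[
K_n\coloneqq\sum_{i<n}\xi_{X_i},\qquad M_n(p)\coloneqq\EE_p[K_n].
\]
It has two parts.
\begin{enumerate}
\item \emph{Memory costs only a power of $\log n$.} The past of the walk is a decision tree that queries the environment. We restart the walk from a randomly delayed position and apply the inequality of O'Donnell, Saks, Schramm and Servedio \cite{OSSS}. This bounds the effect of the past on the future by a small multiple of a derivative in $p$. After a vanishing change of $p$, the mean $M_n$ is then linear in $n$ up to an error $O(\log^{16}n)$.
\item \emph{The response to $p$ exceeds every power of $\log n$.} The derivative $M_n'$ has a representation in terms of the walk and of a dual walk in the same environment. It is bounded below by a sum of non-intersection probabilities for two \emph{independent} annealed walks. We estimate these using only that $\Pi X$ is a planar martingale up to a constant drift.
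\end{enumerate}
On an interval where the velocity is constant, the two statements contradict each other. The use of \cite{OSSS} to prove sharpness goes back to \cite{DRT}. Comparing successive scales at the price of a small change of parameter is also the strategy of \cite{CKR}, where a sharp ballisticity threshold is proved for a one-dimensional walk on the exclusion process.

\subsection{Proof of the main theorem and outline}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Proposition~\ref{prop:limit}, the limit $\rho(p)=\lim M_n(p)/n$ exists and is continuous and non-decreasing, with $\rho(0)=0$ and $\rho(1)=1$. Suppose that $\rho$ is constant on an interval, and choose $a<b$ in its interior. Then \eqref{eq:sandwich} gives $M_m(b)-M_m(a)\le6\log^{16}m$ for all large $m$, so that
\[
\int_a^b\sum_{m=1}^{2n+1}M_m'(p)\,dp=O(n\log^{16}n).
\]
This contradicts Proposition~\ref{prop:response} with $h=17$. Hence $\rho$ is strictly increasing.

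For $p\in\{0,1\}$ the walk is homogeneous and the remaining claims are classical. Let $p\in(0,1)$. Statement (i) follows from Proposition~\ref{prop:tails}, the representation \eqref{eq:coupling} and Hoeffding's inequality for $S^\pm$.

The moments in (ii) are given by Lemma~\ref{lem:regen}. The quenched invariance principle then follows from \cite[Theorem~1.1]{RS}. That theorem applies to i.i.d.\ environments in $d\ge2$ with bounded steps, provided that the walk is directionally transient, $\tau_1$ has a moment of order larger than $176d$, the possible steps are not collinear, and with positive probability a site allows two non-zero steps. The last two conditions follow from (N).

For (iii), let $\ell\cdot v(p)>0$. The probability of ever reaching $\{x\cdot\ell\le-L\}$ is at most $\sum_{n\ge cL}\PP_p(X_n\cdot\ell\le0)$, which by (i) decays faster than any power of $L$. For uniformly elliptic nearest-neighbour walks, such decay in an open set of directions implies $(T')$ by \cite{BDR}, and hence $(T)$ by \cite{GR}.
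\end{proof}

Section~\ref{sec:monotone} contains the coupling and two preliminary estimates. The decoupling inequality is proved in Section~\ref{sec:decoupling} and iterated in Section~\ref{sec:scales}. Section~\ref{sec:response} gives the lower bound on the response. Constants $c,C>0$ may depend on $\mu^\pm$ and $\Pi$ and may change from line to line.

\section{Monotone structure}\label{sec:monotone}

\subsection{The coupling}

Let $S^+$ and $S^-$ be random walks started at $0$ with step laws $\mu^+$ and $\mu^-$, independent of each other and of $\xi$. Put $Z(k,l)\coloneqq S^+_k+S^-_l$. Draw an arrow from $(k,l)\in\mathbb N_0^2$ to $(k+1,l)$ if $\xi_{Z(k,l)}=1$, and to $(k,l+1)$ otherwise. Write $(K_n,n-K_n)$ for the path that follows the arrows from the origin, and set
\begin{equation}\label{eq:coupling}
X_n=S^+_{K_n}+S^-_{n-K_n}.
\end{equation}
Given $\xi$ and the first $n$ steps, the increments of $S^+$ after time $K_n$ and of $S^-$ after time $n-K_n$ are still independent, with their original laws. Hence $X$ has law $P_0^\xi$, and $K_n$ has its previous meaning. We realise $\PP_p$ in this way.

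Directed paths cannot exchange their order without meeting. This has two consequences, which go back to \cite{HS12,HS14}.
\begin{description}
\item[(M1)] Two paths that follow the arrows from points of the same line $\{k+l=t\}$ remain weakly ordered.
\item[(M2)] Changing some of the $\xi_z$ from $0$ to $1$ cannot decrease $K_n$. Therefore $E^\xi_x[\phi(K_n)]$ is non-decreasing in $\xi$ whenever $\phi$ is non-decreasing.
\end{description}
In particular $M_n$ is a non-decreasing polynomial in $p$.

\subsection{Two estimates}

The first estimate is the usual bound on the influences of a monotone decision tree, see \cite{OS}.

\begin{lemma}\label{lem:score}
For $p\in(0,1)$ and $m\ge1$ we have $p(1-p)M_m'(p)\le m^{3/2}$. If $q(p)$ is the probability of an event determined by $K_m$, then
\[
p(1-p)|q'(p)|\le q(p)\sqrt m\log m+2m\,e^{-\frac12\log^2m}.
\]
\end{lemma}

\begin{proof}
Let $\Sigma$ be the sum of $\xi_z-p$ over the distinct sites among $X_0,\dots,X_{m-1}$. Differentiating the probability of a given path, together with the types of the sites it visits, gives $p(1-p)\frac d{dp}\EE_p[\phi(K_m)]=\EE_p[\phi(K_m)\Sigma]$. Now $\Sigma$ is the value at time $m$ of a martingale with increments bounded by $1$. So $\EE_p|\Sigma|\le\sqrt m$, and Azuma's inequality gives $\PP_p(|\Sigma|>\sqrt m\log m)\le2e^{-\frac12\log^2m}$. Both claims follow, since $|\Sigma|\le m$.
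\end{proof}

\begin{lemma}\label{lem:green}
For all $N\ge2$ and $u\in\Z^d$,
\[
\sum_{k+l\le N}\PP\big(Z(k,l)=u\big)\le C\log^3N.
\]
\end{lemma}

\begin{proof}
By symmetry between $S^+$ and $S^-$, it is enough to show that for $s\ge2$
\begin{equation}\label{eq:line}
\sum_{s/2\le k\le s}\PP\big(Z(k,s-k)=u\big)\le\frac{C\log^2s}{s}.
\end{equation}
Choose $z_0,z_1,z_2\in\operatorname{supp}\mu^+$ whose images under $\Pi$ are not collinear. The vectors $z_1-z_0$, $z_2-z_0$ and $v^+-v^-$ are linearly independent. So there is a linear form $\lambda$ with $\lambda(z_0)=\lambda(z_1)=\lambda(z_2)$ and $\lambda(v^+-v^-)=1$.

Among the first $\lceil s/2\rceil$ steps of $S^+$, mark those that lie in $\{z_0,z_1,z_2\}$. Condition on the set of marked indices and on all unmarked steps of both walks. This determines $\lambda_k\coloneqq\lambda(Z(k,s-k))$ for every $k$. If there are $J$ marks and $k\ge s/2$, the local bound for the trinomial distribution shows that the conditional probability of $Z(k,s-k)=u$ is at most $C(1+J)^{-1}\one\{\lambda_k=\lambda(u)\}$.

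For $k<k'$, the difference $\lambda_{k'}-\lambda_k$ is a sum of $k'-k$ independent bounded variables of mean $1$. By Hoeffding's inequality, outside an event of probability $Cs^{-2}$ we have $J\ge cs$, and also $\lambda_k\ne\lambda_{k'}$ whenever $k'-k\ge\log^2s$. This proves \eqref{eq:line}.
\end{proof}

\section{Decoupling through a decision tree}\label{sec:decoupling}

The next proposition compares an increment of $K$ with an independent copy started in a fresh environment.

\begin{proposition}\label{prop:decouple}
For each $\delta>0$ the following holds for all large $N$. Let $1\le w\le t\le N$ and $1\le m\le N$ be integers. Let $f$ be a $[0,1]$-valued function of $(K_i)_{i\le t-w}$, and let $\phi\colon\Z\to[0,1]$ be non-decreasing. Put $\Delta\coloneqq K_{t+m}-K_t$ and
\[
\mathcal E\coloneqq\frac{\log^{13}N}{w}\;p(1-p)\frac d{dp}\EE_p[\phi(K_m)]+e^{-\log^2N}.
\]
Then
\begin{align}
\EE_p[f\,\phi(\Delta+w)]&\ge\EE_p[f]\,\EE_p[\phi(K_m)]-\mathcal E\qquad\text{for }p\in[\delta,1),\label{eq:lower}\\
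\EE_p[f\,\phi(\Delta-w)]&\le\EE_p[f]\,\EE_p[\phi(K_m)]+\mathcal E\qquad\text{for }p\in(0,1-\delta].\label{eq:upper}
\end{align}
\end{proposition}

\begin{proof}
Exchanging the two types replaces $p$ by $1-p$ and $K_n$ by $n-K_n$. Applying \eqref{eq:lower} to the exchanged model and to $x\mapsto1-\phi(m-x)$ gives \eqref{eq:upper}. So we only prove \eqref{eq:lower}.

\medskip\noindent\textbf{Short runs.} Let $r\coloneqq\lceil\log^9N\rceil$, and let $\mathcal B$ be the event that the path makes $r$ consecutive vertical steps before time $N$. On $\mathcal B$ there is $(k,l)\in[0,N]^2$ with $\xi_{Z(k,l+i)}=0$ for all $0\le i<r$. Hence
\[
\PP_p(\mathcal B)\le(N+1)^2\,\EE\big[(1-\delta)^{\#\{S^-_0,\dots,S^-_{r-1}\}}\big].
\]
Cut these steps of $S^-$ into about $r^{1/3}$ blocks of length about $r^{2/3}$. By the central limit theorem, each block visits at least $cr^{1/3}$ sites with probability at least $1/2$, independently of the others. The expectation is therefore at most $Ce^{-c_\delta r^{1/3}}$, and $\PP_p(\mathcal B)\le e^{-\log^2N}$ for large $N$.

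\medskip\noindent\textbf{Random restart.} For $0\le j\le t$ define
\[
f_j\coloneqq\frac fw\,\min\big(r,\;\#\{i\in(t-w,t]\colon K_i=j\}\big).
\]
Then $0\le f_j\le r/w$ and $\sum_jf_j\le f$, with equality in the last bound outside $\mathcal B$. Let $K^{(j)}$ be the number of horizontal steps among the first $m$ steps of the path that follows the arrows from $(j,t-j)$.

If $f_j>0$, then $K_t-w\le j\le K_t$. By (M1) we then have $j+K^{(j)}\le K_{t+m}$, and so $K^{(j)}\le\Delta+w$. It follows that
\begin{equation}\label{eq:restart}
f\,\phi(\Delta+w)\ge\sum_{j=0}^tf_j\,\phi(K^{(j)}).
\end{equation}

\medskip\noindent\textbf{The decision tree.} Fix $j$. Let $Q_j\coloneqq[0,j]\times[0,t-j]$ and $z_j\coloneqq Z(j,t-j)$, and let $\mathcal D_j$ be the $\sigma$-field generated by $(S^+_k)_{k\le j}$ and $(S^-_l)_{l\le t-j}$. Given $\mathcal D_j$, we compute $f_j$ as follows. Follow the path from the origin, and query $\xi_{X_i}$ as long as $i<t$ and $(K_i,i-K_i)\in Q_j$, never querying a site twice. After leaving $Q_j$ the path cannot be in column $j$ at a time $i\le t$. Moreover, if $f_j>0$, its first $t-w$ steps lie in $Q_j$. So the answers do determine $f_j$.

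The path from $(j,t-j)$ uses only increments of $S^\pm$ that are independent of $\mathcal D_j$ and $\xi$. Hence the conditional mean of $\phi(K^{(j)})$ given $\mathcal D_j$ and $\xi$ is $g_{z_j}(\xi)$, where $g_x(\xi)\coloneqq E^\xi_x[\phi(K_m)]$. Note that $\mathbf E_p[g_x]=\EE_p[\phi(K_m)]$ for every $x$.

Let $\xi^{(u)}$ be $\xi$ with the coordinate $u$ resampled, and put $I(u)\coloneqq\mathbf E_p|g_0(\xi)-g_0(\xi^{(u)})|$. By (M2) and Russo's formula,
\begin{equation}\label{eq:russo}
\sum_uI(u)=2p(1-p)\frac d{dp}\EE_p[\phi(K_m)].
\end{equation}
Apply Lemma~\ref{lem:osss} below conditionally on $\mathcal D_j$, and then average. By translation invariance this gives
\begin{equation}\label{eq:cov}
\Big|\EE_p[f_j\,\phi(K^{(j)})]-\EE_p[f_j]\,\EE_p[\phi(K_m)]\Big|\le\frac rw\sum_{i<t}\EE_p\Big[\one\{(K_i,i-K_i)\in Q_j\}\,I(X_i-z_j)\Big].
\end{equation}

\medskip\noindent\textbf{Summing over the restart point.} Condition on the first $i$ steps. On the event in \eqref{eq:cov}, the integers $k=j-K_i$ and $l=t-i-k$ are non-negative. The vector $z_j-X_i$ is a sum of $k$ unused increments of $S^+$ and $l$ unused increments of $S^-$, so it has the law of $Z(k,l)$. The sum over $j$ of the right-hand side of \eqref{eq:cov} is therefore at most
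\[
\frac rw\sum_uI(u)\sum_{k+l\le t}\PP\big(Z(k,l)=-u\big)\le\frac{C\log^{12}N}{w}\sum_uI(u),
\]
by Lemma~\ref{lem:green}. Combining this with \eqref{eq:restart}, \eqref{eq:russo} and $\sum_j\EE_p[f_j]\ge\EE_p[f]-\PP_p(\mathcal B)$ proves \eqref{eq:lower}.
\end{proof}

The lemma we used is the two-function inequality of \cite{OSSS}. We include its short proof.

\begin{lemma}\label{lem:osss}
Let $F(\xi)\in[0,a]$ be computed by a rule that queries a bounded number of distinct coordinates of $\xi$, each chosen according to the previous answers. Let $\delta(z)$ be the probability that $z$ is queried. Then, for every function $g$ of finitely many coordinates,
\[
|\mathbf{Cov}(F,g)|\le a\sum_z\delta(z)\,\mathbf E_p|g(\xi)-g(\xi^{(z)})|.
\]
\end{lemma}

\begin{proof}
Let $\xi^i$ be obtained from $\xi$ by replacing the first $i$ queried coordinates with those of an independent copy. After the last query, the resulting configuration has law $\mathbf P_p$ and is independent of $F(\xi)$. Hence $\mathbf{Cov}(F,g)=\sum_{i\ge1}\mathbf E_p[F(\xi)(g(\xi^{i-1})-g(\xi^i))]$. The first $i-1$ answers determine whether there is an $i$-th query and, if so, its site $z$. Given these answers, $(\xi^{i-1},\xi^i)$ has the law of $(\xi,\xi^{(z)})$. Bounding $F$ by $a$ finishes the proof.
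\end{proof}

\section{Passing to large scales}\label{sec:scales}

Fix a large $m$ and write $\Delta_i\coloneqq K_{(i+1)m}-K_{im}$. Apply Proposition~\ref{prop:decouple} with $N=m^4$ and $\phi(x)=\min(x_+,m)/m$. For $1\le w\le m$, $1\le i\le m^3$ and any $[0,1]$-valued function $f$ of $(K_s)_{s\le im-w}$, we obtain
\begin{equation}\label{eq:mean}
\big|\EE_p[f\Delta_i]-\EE_p[f]\,M_m(p)\big|\le w+1+\frac{C\log^{13}m}{w}\,p(1-p)M_m'(p).
\end{equation}
The lower bound on $\EE_p[f\Delta_i]$ is uniform in $p\in[\delta,1)$, and the upper bound is uniform in $p\in(0,1-\delta]$. With $w=\lceil m^{3/4}\rceil$, Lemma~\ref{lem:score} shows that the right-hand side is at most $m^{0.79}$ for large $m$.

\begin{proposition}\label{prop:limit}
The limit $\rho(p)=\lim_nM_n(p)/n$ exists and is continuous and non-decreasing on $[0,1]$, with $\rho(0)=0$ and $\rho(1)=1$. For each $\delta>0$, all large $m$ and all $p\in[\delta,1-\delta]$,
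\begin{equation}\label{eq:sandwich}
m\,\rho\Big(p-\frac2{\log m}\Big)-3\log^{16}m\le M_m(p)\le m\,\rho\Big(p+\frac2{\log m}\Big)+3\log^{16}m.
\end{equation}
\end{proposition}

\begin{proof}
\textbf{Existence and continuity.} Sum \eqref{eq:mean} over $i$, with $f=1$ and $w=\lceil m^{3/4}\rceil$. For large $m$ and $m^2\le n\le m^4$ this gives $|M_n/n-M_m/m|\le m^{-1/5}$. Put $m_k\coloneqq m^{2^k}$. Every $n\ge m^2$ lies in some interval $[m_k^2,m_k^4]$, so $M_n/n$ converges and
\[
|\rho(p)-M_m(p)/m|\le2m^{-1/5}.
\]
The convergence is locally uniform on $(0,1)$, so $\rho$ is continuous there. The lower bound on $\rho$ is uniform on $[1/2,1)$, and the upper bound is uniform on $(0,1/2]$. Since $M_m(1)=m$ and $M_m(0)=0$, continuity at the endpoints follows. Monotonicity comes from (M2).

\medskip\noindent\textbf{Changing the parameter.} Now take $w=\lceil\log^{16}m\rceil$. Summing \eqref{eq:mean} over $1\le i<m$ gives, uniformly on $[\delta/2,1-\delta/2]$,
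\begin{equation}\label{eq:square}
\big|M_{m^2}/m-M_m\big|\le w+1+\eta M_m',\qquad\eta\coloneqq C\log^{-3}m.
\end{equation}
Let $\theta\coloneqq1/\log m$. There is $p'\in[p,p+\theta]$ with
\[
\eta M_m'(p')\le M_m(p')-M_m(p)+1.
\]
Otherwise $y=M_m(\cdot)-M_m(p)+1$ would satisfy $y'>y/\eta$ on this interval, and so $y(p+\theta)\ge e^{\theta/\eta}>m+1$, which is impossible. Using \eqref{eq:square} at $p'$ and the monotonicity of $M_{m^2}$, we get
\[
\frac{M_{m^2}(p+\theta)}{m^2}\ge\frac{M_m(p)-w-2}{m}.
\]
Iterate this along the scales $m_k$. The changes of parameter add up to $2/\log m$, and the losses add up to at most $3m^{-1}\log^{16}m$. This is the second inequality in \eqref{eq:sandwich}. The first follows by exchanging the two types.
\end{proof}

\begin{proposition}\label{prop:tails}
For $p\in(0,1)$ and $\eps,A>0$ we have $\PP_p(|K_n-n\rho(p)|>\eps n)=O(n^{-A})$.
\end{proposition}

\begin{proof}
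By exchanging the types, it suffices to treat $q_n(\eps)\coloneqq\PP_p(K_n\le(\rho-\eps)n)$, where $\rho=\rho(p)$.

\medskip\noindent\textbf{A first bound.} Let $m=\lfloor\sqrt n\rfloor$ and $w=\lceil m^{3/4}\rceil$. For $i+2\le j<m$, use \eqref{eq:mean} for $\Delta_j$, once with $f=\Delta_i/m$ and once with $f=1$. This gives $|\operatorname{Cov}(\Delta_i,\Delta_j)|\le2m^{1.79}$. Hence $\operatorname{Var}(K_{m^2})\le Cm^{3.79}$, and Chebyshev's inequality yields $q_n(\eps)=O(n^{-1/10})$ for every $\eps>0$.

\medskip\noindent\textbf{Improving the exponent.} Suppose that $q_n(\eps)=O(n^{-\alpha})$ for every $\eps>0$. Fix $\eps$ and an integer $k\ge3/\eps$. Let $m=\lfloor n/k\rfloor$, $w=\lceil m^{9/10}\rceil$ and $q=q_m(\eps)$. Call a block $i<k$ \emph{slow} if $\Delta_i\le(\rho-\eps)m-w$.

We apply \eqref{eq:lower} with $N=n$ and $\phi(x)=\one\{x>(\rho-\eps)m\}$. By Lemma~\ref{lem:score}, its error term satisfies $\mathcal E\le m^{-1/3}q+O(n^{-A})$ for every $A$. Taking $f=1$ shows that each block is slow with probability at most $q+\mathcal E$. Taking for $f$ the indicator that an earlier block is slow shows that two given non-adjacent blocks are both slow with probability at most $(q+\mathcal E)q+\mathcal E$.

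If no two non-adjacent blocks are slow, then at most two blocks are slow, and $K_n>(\rho-2\eps)n$ for large $n$. Therefore
\[
q_n(2\eps)\le k^2(q^2+2\mathcal E)=O\big(n^{-\min(2\alpha,\,\alpha+1/3)}\big).
\]
Finitely many repetitions of this step reach any exponent.
\end{proof}

The last lemma of the section converts such bounds into moments of $\tau_1$, using the construction of \cite{SZ}.

\begin{lemma}\label{lem:regen}
Let $\ell\in\Z^d$ and $a>0$. If $\PP_p(X_n\cdot\ell\le an)$ decays faster than any power of $n$, then the regeneration time $\tau_1$ in direction $\ell$ has all moments.
\end{lemma}

\begin{proof}
The last time $L$ at which $X_n\cdot\ell\le an$ has all moments, and $X_n\cdot\ell\to\infty$. Let $D\coloneqq\inf\{n\colon X_n\cdot\ell<X_0\cdot\ell\}$. We have $\PP_p(D=\infty)>0$. Otherwise the walk would almost surely go below every level it visits, contradicting transience. On $\{D<\infty\}$ we have $D\le L$.

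Make an attempt to regenerate at the first time the walk exceeds level $0$. An attempt fails when the walk goes below the level at which the attempt began. The next attempt then begins when the walk first exceeds its previous maximum. Each attempt begins at a strict record and, until it fails, uses only a half-space that has not been visited before. So the attempts are independent, each distributed as the walk stopped at $D$. A failed attempt raises the level by at most a constant times one plus its duration.

Thus $X_{\tau_1}\cdot\ell$ is bounded by a constant plus a geometric sum of i.i.d.\ variables with all moments. Finally, $\tau_1\le L+X_{\tau_1}\cdot\ell/a$.
\end{proof}

\section{Response through a dual walk}\label{sec:response}

Let $X$ and $X'$ be independent, each with the annealed law $\PP_p$. In particular they move in independent environments. Let $q(t,s)$ be the probability that
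\begin{equation}\label{eq:unique}
X_j+X'_i\ne X_t+X'_s\qquad\text{for all }j\le t,\ i\le s\text{ with }(j,i)\ne(t,s).
\end{equation}

\begin{proposition}\label{prop:response}
For every integer $h\ge1$ there is $c_h>0$ such that, for all large $n$ and all $p\in(0,1)$,
\[
\sum_{m=1}^{2n+1}M_m'(p)\ge\sum_{t,s\le n}q(t,s)\ge c_h\,n\log^hn.
\]
\end{proposition}

\begin{proof}
\textbf{The dual walk.} Define the operators $P^\pm F(x)\coloneqq\sum_e\mu^\pm(e)F(x+e)$. Put
\[
u_s(x)\coloneqq E^\xi_x[K_s],\qquad D_s\coloneqq1+(P^+-P^-)u_s.
\]
The Markov property gives
\begin{equation}\label{eq:u}
u_{s+1}=\xi+\xi P^+u_s+(1-\xi)P^-u_s=P^-u_s+\xi D_s.
\end{equation}
The operators $P^+$ and $P^-$ commute and preserve constants. Applying $P^+-P^-$ to \eqref{eq:u} and adding $1$ therefore yields
\[
D_{s+1}=P^+(\xi D_s)+P^-\big((1-\xi)D_s\big),\qquad D_0=1.
\]
Write $\mu_y$ for the step law at the site $y$. Iterating, we get
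\begin{equation}\label{eq:dual}
D_s(z)=\sum_{y_0=z,\,y_1,\dots,y_s}\ \prod_{k=1}^s\mu_{y_k}(y_k-y_{k-1}).
\end{equation}
Here each step is weighted by the environment at its \emph{end} point. The product in \eqref{eq:dual} is the quenched probability of the path $x'_i\coloneqq y_s-y_{s-i}$, $0\le i\le s$, in the reflected environment $x\mapsto\xi_{y_s-x}$. Its mean is thus the annealed probability of $x'$. Note also that $y_k-y_0=x'_s-x'_{s-k}$.

\medskip\noindent\textbf{Flipping one site.} Fix $z$, and use the superscripts $1$ and $0$ for the environments with $\xi_z$ set to $1$ and to $0$. Let $Q$ be the transition operator of the first of these. By \eqref{eq:u},
\[
u^1_{s+1}-u^0_{s+1}=Q(u^1_s-u^0_s)+\one_{\{z\}}D^0_s.
\]
Iterating this and using Russo's formula, we obtain
\[
M_m'(p)=\sum_z\ \sum_{t+s=m-1}\mathbf E_p\big[Q^t(0,z)\,D^0_s(z)\big].
\]
Expand $Q^t(0,z)$ over paths $x_0=0,\dots,x_t=z$, and expand $D_s^0(z)$ by \eqref{eq:dual}. All terms are non-negative. Keep only those in which $x_j\ne z$ for $j<t$ and the sites $y_1,\dots,y_s$ avoid $\{x_0,\dots,x_t\}$. In such a term the two weights depend on disjoint sets of sites, neither of which contains $z$. Its mean is therefore the product of the annealed probabilities of $x$ and $x'$. The restriction we imposed is exactly \eqref{eq:unique} for the pair $(x,x')$. Hence
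\[
M_m'(p)\ge\sum_{t+s=m-1}q(t,s),
\]
which gives the first inequality of the proposition.

\medskip\noindent\textbf{Counting pairs of times.} Let $Y=\Pi X$ and $Y'=\Pi X'$. Call a set $\mathcal C\subset\R^2$ \emph{one-sided} if $\mathcal C\cap(-\mathcal C)=\emptyset$. Suppose that $Y_j-Y_t\in\mathcal C$ for all $j<t$ and $Y'_i-Y'_s\in\mathcal C$ for all $i<s$, with the same one-sided set $\mathcal C$. Then \eqref{eq:unique} holds.

Let $\bar v\coloneqq\Pi v^+=\Pi v^-$. If $\bar v\ne0$, take $\mathcal C=\{y\colon y\cdot\bar v<0\}$. The process $Y\cdot\bar v$ has bounded steps and constant positive drift, so its expected number of strict records up to time $n$ is at least $cn$. Thus $\sum_{t,s\le n}q(t,s)\ge cn^2$.

If $\bar v=0$, then $Y$ is a martingale with bounded increments. By (N), its conditional covariance matrices are bounded below, uniformly in $p$. Let $\mathcal T_\sigma$ be the sets of times given by Lemma~\ref{lem:hooks}, and let $\mathcal T'_\sigma$ be the corresponding sets for $Y'$. Every pair in $\mathcal T_\sigma\times\mathcal T'_\sigma$ satisfies \eqref{eq:unique}, and these product sets are disjoint. By independence,
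\[
\sum_{t,s\le n}q(t,s)\ge\sum_\sigma\big(\EE_p|\mathcal T_\sigma|\big)^2\ge c_h\,n\log^hn.\qedhere
\]
\end{proof}

In the last two lemmas, $Y$ is a martingale in $\R^2$ with $Y_0=0$, with increments bounded by $b$, and with conditional covariance matrices at least $c_0$ times the identity. Constants may depend on $b$ and $c_0$ but not otherwise on $Y$.

A half-plane alone gives about $\sqrt n$ record times for each path, and so only $n$ pairs. We gain logarithms by turning the half-plane at $h$ freely chosen scales. This is a weak substitute, valid for all such martingales, for the fact that the intersection exponent of two planar Brownian motions is smaller than the half-plane exponent \cite{BL}.

\begin{lemma}\label{lem:hooks}
Fix $h\ge1$. For all large $n$ there are at least $c_h\log^hn$ deterministic one-sided sets $\mathcal C_\sigma$, and pairwise disjoint sets of times $\mathcal T_\sigma\subset[0,n]$ defined from the path, such that $\EE|\mathcal T_\sigma|\ge c_h\sqrt n$ and $Y_j-Y_t\in\mathcal C_\sigma$ whenever $j<t$ and $t\in\mathcal T_\sigma$.
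\end{lemma}

\begin{proof}
\textbf{The sets.} Write $y=(y^1,y^2)$ and call $y^1$ the height. Let $\sigma=\{r_1>\dots>r_h\}$ range over the sets of $h$ powers of $1000$ in $[n^{1/4},10^{-4}\sqrt n]$. There are at least $c_h\log^hn$ of them. Put $A_r\coloneqq\{r\le|y|<4r\}$ and $A_\sigma\coloneqq\bigcup_{r\in\sigma}A_r$, and define
\[
\mathcal C_\sigma\coloneqq\{y\notin A_\sigma\colon y^1<0\}\cup\{y\in A_\sigma\colon y^2<0\}.
\]
This set is one-sided because $A_\sigma=-A_\sigma$. Let $\mathcal T_\sigma$ be the set of $t\le n$ such that $\{Y_j-Y_t\colon j<t\}$ is contained in $\mathcal C_\sigma$ and meets $A_r\cap\{y^1\ge0\}$ for every $r\in\sigma$. If $r\in\sigma\setminus\sigma'$, then $A_r\cap\{y^1\ge0\}$ is disjoint from $\mathcal C_{\sigma'}$. So the sets $\mathcal T_\sigma$ are pairwise disjoint.

\medskip\noindent\textbf{The construction.} Fix $\sigma$ and put $r_0\coloneqq\lfloor\sqrt n/2\rfloor$ and $r_{h+1}\coloneqq2b$. For large $n$ we have $r_i\ge1000\,r_{i+1}$ for $0\le i\le h$. Choose integers $k_0,\dots,k_h$ with
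\[
0.03\,r_i\le k_ir_{i+1}\le0.05\,r_i.
\]
There are at least $\prod_{i=0}^hr_i/(100\,r_{i+1})\ge c_h\sqrt n$ such choices. Starting at time $0$ with $o_0\coloneqq0$, we ask the path to perform climb $0$, hook $1$, climb $1$, \dots, hook $h$, climb $h$, in this order.
\begin{itemize}
\item \emph{Climb $i$} begins within $0.01\,r_i$ of $o_i$. It ends at the first time $T_i$ at which the height is at least $\lambda_i\coloneqq o_i^1+k_ir_{i+1}$. It must last at most $r_i^2$ steps and stay within $0.1\,r_i$ of $o_i$.
\item \emph{Hook $i$} begins at time $T_{i-1}$, and we set $o_i\coloneqq Y_{T_{i-1}}+r_i(5,5)$. For $r_i^2$ steps, the path must follow, to within $0.01\,r_i$, a fixed Lipschitz parametrisation of the polygon $o_i+r_i\Gamma$. Here $\Gamma$ joins in turn the points
\[
(-5,-5),\quad(-1.5,-1.5),\quad(1,-2),\quad(-1.5,-1.5),\quad(0,0).
\]
\end{itemize}
By Lemma~\ref{lem:tube}, each stage succeeds with conditional probability at least $c$. For a climb, apply that lemma to a segment of length $0.08\,r_i$ in the direction of increasing height. So each choice of $(k_i)$ succeeds with probability at least $c^{2h+1}$. On success put $t\coloneqq T_h$, which is at most $n$. Downward induction on $i$ gives
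\begin{equation}\label{eq:end}
|Y_t-o_i|\le0.2\,r_i,\qquad Y_t^1\ge o_i^1+0.03\,r_i\qquad(0\le i\le h).
\end{equation}

\medskip\noindent\textbf{Checking that $t\in\mathcal T_\sigma$.} Let $j<t$ and $y\coloneqq Y_j-Y_t$. We use \eqref{eq:end} in each of four cases.
\begin{itemize}
\item If $j$ belongs to climb $i<h$, then $y^1\le-5r_{i+1}$ and $|y|\le0.3\,r_i$. So $y\notin A_\sigma$ and $y\in\mathcal C_\sigma$.
\item If $j$ belongs to climb $h$, then $y^1<0$ and $|y|\le0.3\,r_h$. Again $y\in\mathcal C_\sigma$.
\item Suppose that $j$ belongs to a diagonal part of hook $i$, so that $Y_j$ is within $0.01\,r_i$ of $o_i-r_i(s,s)$ for some $s\in[0,5]$. Then $y^1\le-0.02\,r_i$ and $|y|\le8r_i$. The only annulus of $A_\sigma$ that can contain $y$ is $A_{r_i}$. If it does, then $s\ge0.55$, and so $y^2<0$. In either case $y\in\mathcal C_\sigma$.
\item If $j$ belongs to the part of hook $i$ between $(-1.5,-1.5)$ and $(1,-2)$, then $y\in A_{r_i}$ and $y^2<0$, so $y\in\mathcal C_\sigma$. Near the vertex $(1,-2)$ we also have $y^1>0$.
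\end{itemize}
Thus $t\in\mathcal T_\sigma$.

\medskip\noindent\textbf{Different choices give different times.} For $i<h$, the difference $Y_t^1-\lambda_i$ lies in $[5r_{i+1},\,5.2\,r_{i+1}+b]$. For $i=h$ it lies in $[0,b]$. Each of these intervals is shorter than the spacing $r_{i+1}$ of the possible values of $\lambda_i$. Hence the path and the time $t$ determine $k_0$, then $o_1$ and $k_1$, and so on. Therefore $|\mathcal T_\sigma|$ is at least the number of successful choices, whose mean is at least $c_h\sqrt n$.
\end{proof}

We finish with the standard support estimate used in the construction.

\begin{lemma}\label{lem:tube}
Let $\psi\colon[0,1]\to\R^2$ be Lipschitz with $\psi(0)=0$, and let $\eps>0$. There is $c>0$ such that, for all large integers $r$ and every finite stopping time $T$,
\[
\PP\big(|Y_{T+j}-Y_T-r\psi(j/r^2)|<\eps r\text{ for all }j\le r^2\ \big|\ \mathcal F_T\big)\ge c.
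\]
\end{lemma}

\begin{proof}
We may take $T=0$. Let $W_j\coloneqq Y_j/r-\psi(j/r^2)$, $U(x)\coloneqq(\eps^2-|x|^2)_+$ and $F\coloneqq U^4$. The function $F$ has bounded derivatives up to order three. On $\{|W_j|<\eps\}$, Taylor's formula gives
\[
\EE[F(W_{j+1})-F(W_j)\mid\mathcal F_j]\ge r^{-2}\big(24c_0|W_j|^2U^2-CU^3\big)-Cr^{-3},
\]
with $U$ evaluated at $W_j$. Since $|W_j|^2=\eps^2-U$, the expression in brackets is at least $-C_1U^4$ for some constant $C_1$. Let $a_j$ be the expectation of $F(W_j)$ on the event that $|W_i|<\eps$ for all $i\le j$. As $F$ vanishes outside the ball, we get $a_{j+1}\ge(1-C_1r^{-2})a_j-Cr^{-3}$. Hence $a_{r^2}\ge e^{-2C_1}\eps^8-C/r$ for large $r$. Since $F\le\eps^8$, the lemma follows.
\end{proof}

\end{document}
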